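\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\bu}{\mathbf u}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Global Well-posedness and Scattering for the Klein--Gordon--Hartree Equation in the Critical Sobolev Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the defocusing Klein--Gordon equation with nonlinearity $(|x|^{-\gamma}*|u|^2)u$ is globally well-posed and scatters for arbitrary data in the scaling critical space $H^{\gamma/2-1}\times H^{\gamma/2-2}$. The result holds in every dimension $d\ge4$ and in the whole intercritical range $2<\gamma<4$. It requires no symmetry, no weights and no a priori bound on the solution. The proof combines a bilinear Morawetz estimate for the time integral of the stress tensor with transport equations for the high frequency part of the solution.
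\end{abstract}

\section{Introduction}
This paper is concerned with the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
\square u+u+(V*|u|^2)u=0\quad\text{in }\R\times\R^d,\qquad V(x)=|x|^{-\gamma},\\
(u,u_t)|_{t=0}=(f_0,f_1),
\end{cases}
\end{equation}
for complex valued $u$, where $\square=\partial_t^2-\Delta$. Smooth solutions conserve the energy
\[
E(u)=\frac12\int\big(|u_t|^2+|\nabla u|^2+|u|^2\big)dx+\frac14\int(V*|u|^2)|u|^2dx.
\]
Write $\vec u=(u,u_t)$ and $\cH^\ell=H^\ell\times H^{\ell-1}$. Throughout the paper $s$ denotes the scaling exponent
\[
s=\frac\gamma2-1 .
\]
For $2<\gamma<4$ we have $0<s<1$, so data in $\cH^s$ generally have infinite energy.

The finite energy theory goes back to Menzala and Strauss \cite{MS} and Mochizuki \cite{Mo}. Miao and Zheng \cite{MZe} proved scattering for all data in $\cH^1$ when $2<\gamma<\min(4,d)$. Below the energy space, Miao and Zhang \cite{MZ} proved global well-posedness in $\cH^\ell(\R^3)$ for $\ell>\gamma/4$ and $2<\gamma<3$, by Bourgain's Fourier truncation method \cite{Bo}. Their exponent lies halfway between $s$ and $1$. Bhimani \cite{Bh} extended the method to modulation spaces. At critical regularity, Miao, Zhang and Zheng \cite{MZZ} treated the massless equation with $\gamma=3$, for radial solutions whose critical norm is assumed to stay bounded.

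The situation for power nonlinearities is similar. For the cubic wave equation on $\R^3$ the critical exponent is $\frac12$, and global well-posedness is known for $\ell>\frac34$ \cite{KPV,GP}, for $\ell=\frac34$ \cite{BC} and for $\ell>\frac{13}{18}$ \cite{Roy}. Dodson \cite{D1,D2} reached the critical space for radial data and powers $3\le p<5$. Without symmetry, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering for $3<p<5$ under an a priori bound on the critical norm. For the cubic Schr\"odinger equation on $\R^3$, Su and Zhao \cite{SZ} recently obtained scattering for general data at every regularity strictly above the critical one.

The question behind these works is whether a defocusing equation is globally well-posed down to its critical regularity. We answer it for \eqref{eq} when $d\ge4$, endpoint included. The Strichartz space $X^s$ in the statement is defined in Section 3.

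\begin{theorem}\label{main}
Let $d\ge4$, $2<\gamma<4$ and $\ell\ge s=\frac\gamma2-1$. For every $(f_0,f_1)\in\cH^\ell$, problem \eqref{eq} has a global solution with $\vec u\in C(\R;\cH^\ell)$ and $u\in X^s(\R)$. It is unique among solutions that lie in $X^s$ locally in time. There are solutions $u_\pm$ of $\square u_\pm+u_\pm=0$ such that
\[
\lim_{t\to\pm\infty}\|\vec u(t)-\vec u_\pm(t)\|_{\cH^\ell}=0 .
\]
Moreover, there are $\eta_0,C>0$ depending only on $d,\gamma$ with the following property. If $N_0\ge1$ and $\|P_{>N_0}(f_0,f_1)\|_{\cH^s}\le\eta_0$, then
\begin{equation}\label{poly}
\sup_t\|\vec u(t)\|_{\cH^s}+\|u\|_{X^s(\R)}\le C\big(N_0+\|(f_0,f_1)\|_{\cH^s}\big)^C .
\end{equation}
The solution depends locally Lipschitz continuously on the data in $\cH^s$, in the norms of \eqref{poly}.
\end{theorem}

To our knowledge this is the first result for an intercritical wave or Klein--Gordon equation that covers all data in the critical Sobolev space.

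\begin{remark}
The exponent is optimal in the sense that, for $\ell<s$, the flow is not $C^3$ at the origin from $\cH^\ell$ to $C([0,T];\cH^\ell)$. Indeed, take $g\neq0$ with $\hat g$ smooth and supported in an annulus. The data $(N^{d/2-s}g(N\cdot),0)$ have norm $\sim N^{\ell-s}$. By rescaling, the cubic Picard term at time $t_0/N$ has norm $\gtrsim N^{\ell-s}$ for a small fixed $t_0$. This is not $O(N^{3(\ell-s)})$.
\end{remark}

\begin{remark}
Theorem \ref{main} includes the range $2<\gamma<3$ of \cite{MZ}, but not the dimension $d=3$, which we leave open. Lemma \ref{static} needs $|x|^{-2}$ to be superharmonic, and Section 3 needs the endpoint Strichartz estimate. Both fail for $d=3$.
\end{remark}

There are two main difficulties. First, the convolution transports energy at infinite speed. We therefore have neither flux estimates on light cones nor a local energy density that could serve as the weight in an interaction Morawetz estimate. Second, for $\gamma\le3$ the slowly varying part of the potential $V*|u|^2$ cannot be treated as a perturbation. In our estimates the interactions at distance $R\gg1$ contribute $R^{3-\gamma}$, and only the gradient of the potential gives a convergent sum. The proof has three steps.

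\medskip
Step 1. We integrate the momentum identity over all time. This produces a static tensor whose divergence is bounded in $L^1$ by the energy. Pairing the tensor with itself gives
\begin{equation}\label{intro}
\iint_{|x-y|\le R}\Big(\int_\R|u(t,x)|^2dt\Big)\Big(\int_\R|\nabla u(t',y)|^2dt'\Big)dx\,dy\lesssim R^4E(u)^2 ,
\end{equation}
and a similar bound for the low frequency part of $u$.

Step 2. We split the high frequency part into narrow beams and show that the density of each beam obeys a transport equation with an integrable source. This turns \eqref{intro} into an estimate at equal times, with $R^3$ in place of $R^4$. The slowly varying potential enters the source through its gradient, and through a term that couples opposite beams. Transversality controls the latter.

Step 3. These estimates bound the flux of energy and momentum across a frequency $N$, over all time, by a superlinear function of the rescaled energies. A downward induction on $N$ then gives \eqref{poly}.

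\medskip
Several ideas come from earlier work. Step 1 builds on Morawetz's inequality \cite{Mor} and on Serre's estimates for positive tensors with controlled divergence \cite{S1,S2}. It uses the Irving--Kirkwood stress of a pair force \cite{IK}; see \cite{S2,AGT} for its positivity in related models. It can be read as an average over rays of the transverse virial identities of \cite{Pa,MZe}. The transversality estimate uses an interaction functional of Glimm's type \cite{Gl}, as in \cite{CKSTT,PV,IT}. Step 3 is a form of the $I$-method \cite{CKSTT}. As in Su and Zhao \cite{SZ}, we estimate the increment through translation invariant bilinear norms on the whole time axis, and we iterate a recursion in frequency against a crude polynomial bound.

Section 2 fixes notation and Section 3 contains the local theory. Section 4 proves the Morawetz estimates. Sections 5 and 6 treat the low and the high frequency part, assuming the bilinear estimates of Lemma \ref{key}. Section 7 proves Theorem \ref{main}, and Section 8 proves Lemma \ref{key}.

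\section{Preliminaries}
Constants depend only on $d$ and $\gamma$ unless indicated. The letter $\theta$ denotes small positive constants, and $L,M,N,\mu$ are dyadic. Norms $\|\cdot\|_q$ of functions of $(t,x)$ are taken in both variables. Fix a smooth even $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
P_{\le N}=\varphi(|D_x|/N),\qquad P_N=P_{\le N}-P_{\le N/2},\qquad Q_{\le N}=\varphi(D_t/N),
\]
and $P_{>N}=1-P_{\le N}$, $Q_{>N}=1-Q_{\le N}$. We write $u_N=P_Nu$, $u_{\le N}=P_{\le N}u$, and so on. Then $V=\sum_\mu V_\mu$, where $V_\mu=\mu^\gamma V_1(\mu\,\cdot)$ and $V_1$ is a real even Schwartz function. For a solution $u$ we set
\[
W=V*|u|^2,\qquad W_\mu=V_\mu*|u|^2,\qquad F=Wu .
\]
The rescaled function
\begin{equation}\label{scale}
u^{(M)}(t,x)=M^{s-d/2}u(t/M,x/M)
\end{equation}
solves $\square u+m^2u+F=0$ with $m=1/M$. Its energy, with mass term $m^2|u|^2$, is $M^{2s-2}E(u)$. For any mass $m$ let $\omega=\sqrt{m^2-\Delta}$ and $u^\pm=\frac12(u\mp i\omega^{-1}u_t)$. Then
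\begin{equation}\label{half}
u=u^++u^-,\qquad u_t=i\omega(u^+-u^-),\qquad \partial_tu^\pm=\pm i\omega u^\pm\pm\tfrac i2\omega^{-1}F .
\end{equation}

\begin{definition}
For functions $f,g$ on $\R^{1+d}$ and $R>0$, let
\[
B_R(f,g)^2=\sup_{t_0,x_0}\int_\R\iint_{|x-y|\le R}|f(t,x)|^2|g(t+t_0,y+x_0)|^2dx\,dy\,dt .
\]
An \emph{average} of $f$ is its convolution with a complex measure on $\R^{1+d}$ of total variation $O(1)$.
\end{definition}

The quantity $B_R$ is symmetric, and it is a translation invariant seminorm in each argument. So bounds for $B_R$ pass to averages. Also $B_R\le B_{2R}\lesssim B_R$.

\begin{lemma}
We have
\begin{gather}
B_R(f,g)\le\|f\|_2\,\sup_{t,x}\|g(t)\|_{L^2(B(x,R))},\label{B1}\\
\|(V_\mu*(g_1g_2))\,g_3g_4\|_1\lesssim\mu^\gamma B_{1/\mu}(g_1,g_3)\,B_{1/\mu}(g_2,g_4).\label{quad}
\end{gather}
If $f$ has spatial frequency $O(1)$ and $R\le1$, then
\begin{equation}\label{B2}
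B_R(f,g)\lesssim R^{d/2}B_1(f,g).
\end{equation}
Estimate \eqref{quad} gains a factor $\mu$ if $V_\mu$ is replaced by $\nabla V_\mu$. It also gains $\mu$ if $(V_\mu*(g_1g_2))g_3$ is replaced by $[T,V_\mu*(g_1g_2)]g_3$, where $T$ is a spatial convolution whose kernel has first moment $O(1)$.
\end{lemma}
\begin{proof}
The first bound is immediate. The second follows from $|V_\mu|\lesssim\mu^\gamma\langle\mu x\rangle^{-d-1}$ and the Cauchy--Schwarz inequality. For \eqref{B2} use $|f|^2\lesssim\langle x\rangle^{-d-1}*|f|^2$. For the commutator use $U(x-y)-U(x)=-\int_0^1y\cdot\nabla U(x-\tau y)\,d\tau$.
\end{proof}

In \eqref{quad} we call $g_1,g_2$ the \emph{inner} and $g_3,g_4$ the \emph{outer} functions. We may match inner with outer functions in either way.

Fix an even function $\Phi^0\sim\langle(t,x)\rangle^{-d-3}$ on $\R^{1+d}$, with integral $1$ and Fourier support in the unit ball. One is obtained by convolving that weight with the square of a band limited Schwartz function. For a dyadic $\kappa\le2^{-20}$, fixed in the next lemma, put
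\[
\Phi=\kappa^{d+1}\Phi^0(\kappa\,\cdot),\qquad\Phi_L=L^{d+1}\Phi(L\,\cdot),\qquad\phi=\int\Phi\,dt,\qquad\phi_L=L^d\phi(L\,\cdot).
\]

\begin{definition}
Let $\mathcal P$ be the set of real symbols $p$ with $\|p\|_{C^{d+2}}\le1$ that are supported in a ball $B(\xi_p,\kappa)$ with $\frac12\le|\xi_p|\le2$. The functions $w^\pm=p(D/L)u^\pm$, $p\in\mathcal P$, are the \emph{beams} of frequency $L$. The \emph{velocity} of $w^\pm$ is $\mp\xi_p/|\xi_p|$.
\end{definition}

\begin{lemma}\label{current}
Let $\kappa$ be small, $m\le\kappa$, and $\psi\in\{\omega,\omega^{-1}\}$. If $w$ has Fourier support in $B(\xi_p,\kappa)$, then $2\im(\bar w\,\psi(D)w)=-\nabla\cdot j_\psi$, where $|j_\psi|$ is bounded by an average of $|w|^2$ and
\[
\Phi*|j_\psi|\lesssim\Phi*|w|^2,\qquad\Phi*\Big|j_\omega-\frac{\xi_p}{|\xi_p|}|w|^2\Big|\le\frac1{10}\,\Phi*|w|^2 .
\]
\end{lemma}
\begin{proof}
Let $j_\psi$ be the Hermitian form in $w$ with symbol $\int_0^1\nabla\psi(\tau\xi+(1-\tau)\xi')\,d\tau$. Subtract $\nabla\psi(\xi_p)$ and cut off to $B(\xi_p,2\kappa)^2$. The derivatives of order $k$ of the result are $O(\kappa^{1-k})$. Hence
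\[
\big|j_\psi-\nabla\psi(\xi_p)|w|^2\big|\le C\kappa\,\big(\kappa^d\langle\kappa x\rangle^{-2d-4}\big)*|w|^2 .
\]
The convolution of this kernel with $\Phi$ is at most $C\Phi$, and $|\nabla\omega(\xi_p)-\xi_p/|\xi_p||\le C\kappa$. These constants do not depend on $\kappa$.
\end{proof}

From now on $\kappa$ is fixed. By \eqref{half}, a beam of frequency $1$ satisfies
\begin{equation}\label{beameq}
\partial_t|w^\pm|^2=\pm\nabla\cdot j_\omega\mp\im\big(\overline{w^\pm}\,p(D)\omega^{-1}F\big).
\end{equation}

\section{Local existence in the critical space}
In this section $m=1$ and $N\ge1$. Put $\triangle_1=P_{\le1}$, and $\triangle_N=P_N$ for $N\ge2$. Let $r=\frac{2(d-1)}{d-3}$, let $x_j'$ denote the variables other than $x_j$, and let
\[
\cB=\sum_{j=1}^dL^r_{x_j'}L^2_{x_j},\qquad\cB'=\bigcap_{j=1}^dL^{r'}_{x_j'}L^2_{x_j}.
\]
If $f$ has frequency $O(N)$, the H\"older and Bernstein inequalities give
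\begin{equation}\label{bern}
\|f\|_\cB\lesssim N\|f\|_{L^2},\quad\|f\|_{L^r}\lesssim N^{\frac1{d-1}}\|f\|_\cB,\quad\|f\|_{L^2(B(x,R))}\lesssim R\min(1,NR)^{\frac{d-2}2}\|f\|_\cB .
\end{equation}
On a time interval $I$ we define
\begin{gather*}
\|f\|_{X_N}=\|f\|_{L^\infty_tL^2_x}+N^{-\frac12}\|f\|_{L^2_t\cB},\qquad\|G\|_{Y_N}=\sup_{\|f\|_{X_N}\le1}\|fG\|_1,\\
\|f\|_{X^\ell}^2=\sum_NN^{2\ell}\|\triangle_Nf\|_{X_N}^2,\qquad\|G\|_{Y^\ell}^2=\sum_NN^{2\ell}\|\triangle_NG\|_{Y_N}^2,\\
\|f\|_Z^5=\sum_N\big(N^\alpha\|\nabla\triangle_Nf\|_5\big)^5,\qquad\alpha=s-1-\frac d2+\frac{d+1}5 .
\end{gather*}
By duality, $\|G\|_{Y_N}\sim\inf(\|G_1\|_{L^1L^2}+N^{1/2}\|G_2\|_{L^2\cB'})$, the infimum being over $G=G_1+G_2$. Together with \eqref{bern}, the next lemma is a physical space form of the improved Strichartz estimate of Klainerman and Tataru \cite{KlT}.

\begin{lemma}\label{strich}
If $(\partial_t\mp i\omega)w=G$ on $I\ni t_0$, then $\|w\|_{X^\ell}\lesssim\|w(t_0)\|_{H^\ell}+\|G\|_{Y^\ell}$.
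\end{lemma}
\begin{proof}
Split $\triangle_Nw$ smoothly into $d$ pieces, with $\langle\xi_j\rangle\sim N$ on the $j$th, and take the Fourier transform in $x_j$. For fixed $\xi_j$ we get the Klein--Gordon propagator on $\R^{d-1}$, with mass $\sim N$ and frequency $O(N)$. By stationary phase it maps $L^1$ to $L^\infty$ with norm $O((N/|t|)^{(d-1)/2})$.

The theorem of Keel and Tao \cite{KT} states that an $L^2$ bounded propagator with decay $|t|^{-b}$, $b>1$, obeys the homogeneous and retarded estimates for the pairs $(\infty,2)$ and $(2,\frac{2b}{b-1})$. We apply it with $b=\frac{d-1}2$ in the time variable $t/N$. Integration in $\xi_j$ and Minkowski's inequality finish the proof.
\end{proof}

\begin{lemma}\label{tri}
We have $\|f\|_Z\lesssim\|f\|_{X^s}$. Let $\mathcal N(g_1,g_2,g_3)=(V*(g_1\bar g_2))g_3$. For $i=1,2,3$ and $\ell\ge s$,
\begin{align}
\|\omega^{-1}\mathcal N(g_1,g_2,g_3)\|_{Y^s}&\lesssim\|g_i\|_Z^\theta\|g_i\|_{X^s}^{1-\theta}\prod_{j\ne i}\|g_j\|_{X^s},\label{t1}\\
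\|\omega^{-1}\mathcal N(g,g,g)\|_{Y^\ell}&\lesssim_\ell\|g\|_Z^\theta\|g\|_{X^s}^{2-\theta}\|g\|_{X^\ell},\label{t2}\\
\|\triangle_N\mathcal N(g,g,g)\|_2&\lesssim N^{\frac32-s}\|g\|_{X^s}^3 .\label{t3}
\end{align}
\end{lemma}
\begin{proof}
For $f$ of frequency $O(N)$ we claim that
\begin{equation}\label{interp}
N^{\alpha-s}\|\nabla f\|_5\lesssim\|f\|_{X_N},\qquad N^{-\frac{d-1}4}\|f\|_4\lesssim\big(N^{\alpha-s}\|\nabla f\|_5\big)^\theta\|f\|_{X_N}^{1-\theta}.
\end{equation}
By scaling take $N=1$ and $\|f\|_{X_1}=1$. Interpolating $L^\infty L^2$ with $L^2L^r$ bounds $f$ in $L^q_{t,x}$ and in $L^4_tL^{q_1}_x$ for some $q,q_1<4$. This gives the first claim. It also gives $\|P_{\le\delta}f\|_4\lesssim\delta^\theta$ and $\|P_{>\delta}f\|_4\lesssim(\delta^{-1}\|\nabla f\|_5)^\theta$, and the second claim follows by choosing $\delta$.

Now let $g_j$ be dyadic pieces of frequency $N_j$, where $g_4$ is a test function of frequency $N_4=N$. Put $I_\mu=\iint(V_\mu*(g_1\bar g_2))g_3\bar g_4$. Order the frequencies as $n_1\le n_2\le n_3\le n_4$. Then $I_\mu=0$ unless $n_3\sim n_4$. If $n_1\ll n_2$, we also need $\mu\gtrsim n_2$. Decompose space into cubes of side $1/\mu$. Use the last bound of \eqref{bern} for the two lowest frequencies, and the Cauchy--Schwarz inequality over cubes for the other two. This gives
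\[
\frac{|I_\mu|}{\prod_j\|g_j\|_{X_{N_j}}}\lesssim\mu^{2s}\prod_{k=1}^2n_k^{\frac12}\min\Big(1,\frac{n_k}\mu\Big)^{\frac{d-2}2}\lesssim n_1^{\frac32}n_2^{2s-\frac12}\min\Big(\frac\mu{n_2},\frac{n_2}\mu\Big)^\theta,
\]
since $d\ge4$ and $2<\gamma<d$. Treating $s\ge\frac12$ and $s<\frac12$ separately, we find
\[
n_1^{\frac32}n_2^{2s-\frac12}\frac{N^{s-1}}{(N_1N_2N_3)^s}\sim n_1^{\frac32-s}n_2^{s-\frac12}n_4^{-2s}N^{2s-1}\le\Big(\frac{n_1}{n_4}\Big)^{\min(2s,\frac12)}.
\]
We also have $|I_\mu|\lesssim\mu^{\gamma-d}\prod_j\|g_j\|_4$. By \eqref{interp}, this second bound contains the $L^5$ norm of $\nabla g_i$, and after normalization it loses only powers of the ratios of $\mu,n_1,\dots,n_4$. A geometric mean with a small weight on the second bound therefore keeps the off-diagonal decay. Summation gives \eqref{t1}. Since $N\lesssim\max(N_1,N_2,N_3)$, it also gives \eqref{t2}.

For \eqref{t3} take $g_4\in L^2_{t,x}$ in the first estimate. If $g_4$ is one of the two lowest functions, apply the first bound of \eqref{bern} to it. Otherwise apply that bound to the lowest function, in $L^\infty_t$. In both cases we lose at most $N^{1/2}$.
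\end{proof}

\begin{proposition}\label{lwp}
\begin{enumerate}
\item[(i)] Data in $\cH^s$ have a unique local solution in $X^s$, and higher regularity persists. If the data lie in every $\cH^\ell$, the solution is global.
\item[(ii)] Let $u$ be a solution on $I$ that is locally in $X^s$, with $\sup_I\|\vec u\|_{\cH^s}+\|u\|_{Z(I)}\le A$. Then $\|u^\pm\|_{X^s(I)}\lesssim(1+A)^C$.
\item[(iii)] If $u,\tilde u$ are solutions bounded by $A$ in $X^s(\R)$, then
\[
\|u^\pm-\tilde u^\pm\|_{X^s}\lesssim_A\|\vec u(0)-\vec{\tilde u}(0)\|_{\cH^s},\qquad\|u^\pm\|_{X^\ell}\lesssim_{A,\ell}\|\vec u(0)\|_{\cH^\ell}.
\]
If $\vec u(0)\in\cH^\ell$ with $\ell\ge s$, then $u$ scatters in $\cH^\ell$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let the free solution have norm $A\ge1$ in $X^s(I)$ and norm $\delta$ in $Z(I)$. On the $X^s$ ball of radius $\varrho\le1$ around it, \eqref{t1} shows that the Duhamel term is $O(\delta^\theta A^3+\varrho^3)$, with Lipschitz constant $O((\delta+\varrho)^\theta A^2)$. Taking $\varrho$ and then $\delta$ small gives a contraction. Uniqueness follows from \eqref{t1} on short intervals, and persistence from \eqref{t2}. For data bounded in $\cH^1$, the $N$th term in the $Z(I)$ norm of the free solution is $O(N^{s-1}\min(1,N|I|)^{1/5})$. The existence time thus depends only on the energy, which proves (i).

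For (ii), divide $I$ into $O((1+A)^C)$ intervals on which $\|u\|_Z^\theta\ll(1+A)^{-2}$. On each of them, \eqref{t1} and a continuity argument give $\|u^\pm\|_{X^s}\lesssim A$. A similar subdivision proves the estimates in (iii). Finally, \eqref{t2} shows that $\|\omega^{-1}F\|_{Y^\ell(\{|t|\ge T\})}\to0$ as $T\to\infty$, which gives scattering.
\end{proof}

\section{Morawetz estimates for the low frequency part}
We begin with an inequality in which time does not appear.

\begin{lemma}\label{static}
Let $d\ge4$. Let $n\ge0$ be a function and $H$ a field of nonnegative symmetric matrices on $\R^d$, both integrable together with all their derivatives. Put $b=\nabla\cdot H-\frac14\nabla\Delta n$. Then for all $y$ and $R>0$,
\[
\int\frac{n(x)}{|x-y|^3}dx\lesssim\|b\|_{L^1},\qquad\iint_{|x-x'|\le R}n(x)\tr H(x')\,dx\,dx'\lesssim R^4\|b\|_{L^1}^2 .
\]
\end{lemma}
\begin{proof}
Put $q=-\frac14\Delta n$ and $S=H+qI$, so that $\nabla\cdot S=b$. Write $z=x-y$, $\hat z=z/|z|$, $\Pi=I-\hat z\otimes\hat z$ and $A_\perp=\tr(\Pi A)$. All the kernels that we differentiate in the next three paragraphs have locally integrable derivatives, because $d>3$.

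Test $\nabla\cdot S=b$ against $\hat z$. Since $-\Delta|z|^{-1}=(d-3)|z|^{-3}$, we get
\begin{equation}\label{mor1}
\int\frac{H_\perp(x)}{|z|}dx+\frac{(d-1)(d-3)}4\int\frac{n(x)}{|z|^3}dx\le\|b\|_{L^1}.
\end{equation}
This proves the first claim. For symmetric matrix fields define the symmetric bilinear form
\[
\cQ(A,A')=\iint\frac{A_\perp(x)A'_\perp(y)-\tr\big(\Pi A(x)\Pi A'(y)\big)}{|z|^2}dx\,dy .
\]
Nonnegative matrices satisfy $\tr(AA')\le\tr A\tr A'$, so $\cQ(H,H)\ge0$.

We next bound $\cQ(S,S)$. Let $G=\log|z|$, so that $\nabla G=\hat z/|z|$ and $G_{jk}=(\delta_{jk}-2\hat z_j\hat z_k)/|z|^2$. Expand $\Pi$, use the symmetry in $x,y$, and integrate by parts in $x_j$:
\begin{align*}
\cQ(S,S)&=\iint G_{jk}\big(S_{jk}(x)\tr S(y)-S_{jl}(x)S_{lk}(y)\big)\\
&=-\iint\frac{(b(x)\cdot\hat z)S_\perp(y)-\Pi b(x)\cdot S(y)\hat z}{|z|}.
\end{align*}
For fixed $x$, testing $\nabla\cdot S=b$ in $y$ against $(b(x)\cdot\hat z)\hat z$ gives
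\[
\int(b(x)\cdot\hat z)(b(y)\cdot\hat z)\,dy=\int\frac{(b(x)\cdot\hat z)S_\perp(y)+\Pi b(x)\cdot S(y)\hat z}{|z|}dy .
\]
Therefore
\[
\cQ(S,S)=\iint(b(x)\cdot\hat z)(b(y)\cdot\hat z)-2\iint\frac{(b(x)\cdot\hat z)\big(H_\perp+(d-1)q\big)(y)}{|z|}.
\]
Since $|\Delta(\hat z/|z|)|\lesssim|z|^{-3}$, estimate \eqref{mor1} yields
\begin{equation}\label{mor2}
\Big|\iint\frac{(b(x)\cdot\hat z)q(y)}{|z|}\Big|+|\cQ(S,S)|\lesssim\|b\|_{L^1}^2 .
\end{equation}

On the other hand, $\cQ(S,S)=\cQ(H,H)+2\cQ(S,qI)-\cQ(qI,qI)$. Here
\[
\cQ(A,qI)=(d-2)\iint\frac{A_\perp(x)q(y)}{|z|^2},\qquad\frac{2S_\perp}{|z|^2}=\frac{\tr H+dq}{|z|^2}+G_{jk}S_{jk}.
\]
Integrating the last term by parts, we arrive at
\[
\frac{\cQ(S,S)-\cQ(H,H)}{d-2}=\iint\frac{\tr H(x)\,q(y)}{|z|^2}+\iint\frac{q(x)q(y)}{|z|^2}-\iint\frac{(b(x)\cdot\hat z)q(y)}{|z|}.
\]
The middle term is nonnegative because $|z|^{-2}$ is positive definite. By \eqref{mor2},
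\[
\int\tr H\cdot\big((-\Delta|z|^{-2})*n\big)\,dx\lesssim\|b\|_{L^1}^2 .
\]

For $d\ge5$ we have $-\Delta|z|^{-2}=2(d-4)|z|^{-4}$, and the second claim follows. For $d=4$ this distribution is $4\pi^2\delta_0$. We then apply the inequality to the convolutions of $n$ and $H$ with $|B(0,R)|^{-1}\mathbf 1_{B(0,R)}$, which does not increase $\|b\|_{L^1}$.
\end{proof}

Write $[g](x)=\int_\R|g(t,x)|^2dt$. Let $m>0$, and let $v$ be smooth in $t$ with values in every $H^k$. With $f=\square v+m^2v+(V*|v|^2)v$, $0<N\le\infty$ and $\phi_\infty=\delta_0$, put
\begin{equation}\label{size}
\cE(v;N)=\sup_tE(v)+\|\phi_N*\re(\bar f\nabla v-\bar v\nabla f)\|_1 .
\end{equation}

\begin{proposition}\label{mor}
For two such functions $v,v'$, all $x_0$, and $R\ge\max(1/N,1/N')$,
\[
\int_{B(x_0,R)}[v]\lesssim R^3\cE(v;N),\qquad\iint_{|x-y|\le R}[v](x)[\nabla v'](y+x_0)\lesssim R^4\cE(v;N)\cE(v';N').
\]
\end{proposition}
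\begin{proof}
Define the nonnegative matrix field
\[
\Sigma(x)=\frac\gamma4\int_{\R^d}\int_0^1\frac{z\otimes z}{|z|^{\gamma+2}}\,|v(x+\tau z)|^2|v(x-(1-\tau)z)|^2d\tau\,dz .
\]
Testing against a vector field and symmetrizing in the two particles shows that $\nabla\cdot\Sigma=\frac12|v|^2\nabla(V*|v|^2)$. Hence
\[
\partial_t\Big(\re(\bar v_t\nabla v)-\tfrac14\nabla\partial_t|v|^2\Big)=\nabla\cdot\big(\re(\nabla\bar v\otimes\nabla v)+\Sigma\big)-\tfrac14\nabla\Delta|v|^2+\tfrac12\re(\bar f\nabla v-\bar v\nabla f).
\]
Multiply by $\varphi(t/T)$, integrate in $t$ and convolve with $\phi_N$. We obtain
\[
n=\phi_N*\int\varphi(t/T)|v|^2dt,\qquad H=\phi_N*\int\varphi(t/T)\big(\re(\nabla\bar v\otimes\nabla v)+\Sigma\big)dt
\]
as in Lemma \ref{static}, with $\|b\|_{L^1}\lesssim(1+(mT)^{-1})\cE(v;N)$. Here both time derivatives on $|v|^2$ were moved to the cutoff. Construct $(n',H')$ in the same way from the translate of $v'$.

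Apply the lemma to $(n,H)/\cE(v;N)+(n',H')/\cE(v';N')$, discard the nonnegative terms that are not needed, and let $T\to\infty$. The mollifiers can be removed because $\phi_N*\mathbf 1_{B(0,2R)}\gtrsim\mathbf 1_{B(0,R)}$ for $R\ge1/N$.
\end{proof}

From now on $u\neq0$ is a global solution of \eqref{eq} with data in every $\cH^\ell$. With $\nu=s/100$ define
\begin{equation}\label{env}
\cE_N=\inf_{N\le N'\le\infty}\cE(u_{\le N'};N'),\qquad\epsilon_N=N^{s-1}\cE_N^{1/2},\qquad c_N=\sup_{N'\ge N}(N/N')^\nu\epsilon_{N'},
\end{equation}
where $u_{\le\infty}=u$. Then $\cE_N$ is nondecreasing and $\cE_N\le E(u)$. Hence
\begin{equation}\label{slow}
\sum_{N\ge1}\epsilon_N^2<\infty,\qquad\epsilon_{N/2}\le2\epsilon_N,\qquad c_{N/2}\le2c_N .
\end{equation}
The rescaling \eqref{scale} only shifts the index of $\epsilon_N$. Since $u_{\le L}$ is an average of $u_{\le N'}$ for $N'\ge2L$, the kinetic and potential energies give
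\begin{equation}\label{en}
\|(\omega u_{\le L},\partial_tu_{\le L})\|_{L^\infty L^2}^2\lesssim\cE_{2L},\qquad\|u_{\le L}(t)\|_{L^2(B(x,R))}^4\lesssim R^\gamma\cE_{2L}.
\end{equation}
For the same reason, Proposition \ref{mor} gives, for $L'\gtrsim L$ and $R\gtrsim1/L$,
\begin{equation}\label{M}
\int_{B(x_0,R)}[u_{\le L}]\lesssim R^3\cE_{2L},\qquad\iint_{|x-y|\le R}[u_{\le L}](x)[\nabla u_{\le L'}](y+x_0)\lesssim R^4\cE_{2L}\cE_{2L'} .
\end{equation}

\begin{proposition}\label{crude}
The number $\cX=1+\sum_\pm\|u^\pm\|_{X^s(\R)}$ is finite, and $\cX\lesssim(1+\sum_{N\ge1}\epsilon_N^2)^{C}$.
\end{proposition}
\begin{proof}
By \eqref{en}, $\sup_t\|\vec u\|_{\cH^s}^2\lesssim\sum\epsilon_N^2$. Let $g$ be $\nabla\triangle_Nu$ after rescaling $N$ to $1$. Then $\|g_t\|_\infty\lesssim\epsilon_{4N}$, and hence $\sup_t|g|^3\le3\|g_t\|_\infty[g]\lesssim\epsilon_{4N}[g]$. Moreover $[g]\lesssim\phi*[u_{\le2}]$ and $[g]\lesssim\phi*[\nabla u_{\le2}]$. So \eqref{M} gives
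\[
\|g\|_5^5\lesssim\epsilon_{4N}\int[g]^2dx\lesssim\epsilon_{4N}^5 .
\]
Thus $\|u\|_Z^2\lesssim\sum\epsilon_N^2$, and Proposition \ref{lwp}(ii) applies.
\end{proof}

\section{Energy and momentum estimates for the low frequency part}
We first introduce a quantity that measures how well the beams are transported.

\begin{definition}\label{beta}
For $M\ge\kappa^{-1}$, let $\beta_M$ be the infimum of the numbers $\beta$ for which the rescaled solution $u^{(M)}$ has the following two properties.
\begin{enumerate}
\item[(a)] $\|P_1F\|_2+\|Q_{>1}P_{\le1}F\|_2\le\beta$.
\item[(b)] For each beam $w$ of frequency $1$ and velocity $e$, the density $\rho=\Phi*|w|^2$ satisfies an equation
\begin{equation}\label{transport}
\partial_t\rho+\nabla\cdot j=\sigma,\qquad|j-e\rho|\le\tfrac15\rho,
\end{equation}
with $\|\sigma\|_1\le\beta^2$.
\end{enumerate}
Put $a_M=\sup_{M'\ge M}(M/M')^\nu\beta_{M'}$.
\end{definition}

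In (b) one may take $j=\mp\Phi*j_\omega$, by \eqref{beameq} and Lemma \ref{current}. Then \eqref{t1} and \eqref{t3} give the crude bound
\begin{equation}\label{terminal}
a_M\lesssim\cX^3 .
\end{equation}

\begin{proposition}\label{low}
Let $\iota_M^2=M^{2s-2}E(u_{\le M})|_{t=0}$. If $M\ge\kappa^{-2}$ and $c_M\le1$, then
\[
\epsilon_M^2\le\iota_M^2+Cc_M(c_M+a_{\kappa M})^2 .
\]
\end{proposition}

The following conventions hold in Sections 5, 6 and 8. We fix $M\ge\kappa^{-2}$ and write $u$ for $u^{(M)}$, so that $m\le\kappa^2$. We put
\[
\lambda=2^{-10},\qquad c=c_M,\qquad a=c_M+a_{\kappa M},\qquad\tilde a=c^{\frac14}a^{\frac34}.
\]
The notation $A\lessapprox A'$ means $A\lesssim(1+c)^CA'$. An exponent $x+$ stands for $x+k\nu$ with some $k\le10$. Let
\[
\bu_{\le L}=(u_{\le L},L^{-1}\partial_tu_{\le L}),\qquad\bu_L=(u_L,L^{-1}\partial_tu_L).
\]
By \eqref{half}, $\bu_L$ is a finite sum of averages of beams of frequency $L$. Conversely, such a beam is a sum of averages of the $\bu_{L'}$ with $L/4\le L'\le4L$.

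For $L\ge\kappa$, \eqref{en} and Definition \ref{beta} give
\begin{equation}\label{basic}
L\|\bu_L\|_{L^\infty L^2}+\|\nabla_{t,x}u_{\le L}\|_{L^\infty L^2}\lesssim cL^{1-s+},\qquad\|P_LF\|_2+\|Q_{>L}P_{\le L}F\|_2\lesssim aL^{\frac32-s+}.
\end{equation}
For a beam $w$ of frequency $L\ge\lambda/8$, the density $\rho=\Phi_L*|w|^2$ satisfies \eqref{transport} with
\begin{equation}\label{rho}
\|\rho\|_{L^\infty L^1}\lesssim c^2L^{-2s+},\qquad\|\sigma\|_1\lesssim a^2L^{-2s+}.
\end{equation}
The symbol of $\square+m^2$ has size $\sim\tau^2$ where $|\tau|\ge8L$ and $|\xi|\le2L$. Hence
\begin{equation}\label{off}
\|Q_{>\Lambda L}\bu_{\le L}\|_2\lesssim\Lambda^{-1}aL^{-\frac12-s+}\qquad(\Lambda\ge8,\ L\ge\kappa).
\end{equation}

The next lemma is the core of the argument. It is proved in Section 8.

\begin{lemma}\label{key}
\begin{enumerate}
\item[(i)] Let $L,L'\ge\lambda/8$, $L'\gtrsim L$ and $R\gtrsim1/L$. Then
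\begin{align}
B_R(\bu_{\le L},\bu_{L'})&\lesssim R^{\frac32}L^{1-s+}L'^{\,-s+}\,ca,\label{K1}\\
B_R(\bu_{\le L},\bu_{L'})+L'^{\,-1}B_R(\bu_{\le L},\nabla u_{\le L'})&\lesssim R^2L^{\frac32-s+}L'^{\,-s+}\,c\tilde a.\label{K2}
\end{align}
\item[(ii)] Let $\mu\le1$, and let $w^\pm=p(D/L)u^\pm$ with the same $p\in\mathcal P$. Suppose that $U=W_\mu$ and $L=1$, or that $U=\partial_tV_\mu*|u_{\le1}|^2$ and $L\ge1$. Then
\begin{equation}\label{K3}
\|\Phi*(U\,\overline{w^+}\,w^-)\|_1\lessapprox\mu^sL^{-2s+}\,ca^2 .
\end{equation}
The same holds if $w^\pm$ are replaced by averages of them.
\end{enumerate}
\end{lemma}

We record some consequences of part (i). A \emph{factor} is a finite sum of averages of $u$ and of $\partial_tu_{\le\lambda^{-2}}$. It is \emph{moderate} if its Fourier support lies in $|\xi|\le\lambda^{-2}$, and \emph{high} if its Fourier support lies in $|\xi|\ge\lambda/8$. Complex conjugates are ignored in this terminology. Let $R=1/\mu\ge\lambda$.

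By \eqref{en} and \eqref{basic}, any factors $g,g'$ satisfy
\begin{equation}\label{mass}
\|g(t)\|_{L^2(B(x,R))}^2\lesssim c(1+c)R^{\frac\gamma2},\qquad\|V_\mu*(gg')\|_\infty\lesssim c(1+c)\mu^{\frac\gamma2}.
\end{equation}
Pair $g$ with an $L^2$ test function in \eqref{quad} and use \eqref{B1}. For a factor $g$ and arbitrary $g_2,g_3$ this gives
\begin{equation}\label{L2}
\|(V_\mu*(gg_2))g_3\|_2\lessapprox\mu^{\frac{3\gamma}4}B_R(g_2,g_3).
\end{equation}
Suppose that one of two factors $g,g'$ is moderate and that one of them, possibly the same, is high. Summing \eqref{K1} and \eqref{K2} over $L'$ gives
\begin{equation}\label{pair}
B_R(g,g')\lesssim c\min(R^{\frac32}a,R^2\tilde a).
\end{equation}
Now consider \eqref{quad} with moderate outer factors and at least two high factors. The matching can be chosen so that each pair contains a high factor. Therefore
\begin{equation}\label{two}
\|(V_\mu*(g_1g_2))g_3g_4\|_1\lesssim c^2\min(\mu^{\gamma-3}a^2,\mu^{\gamma-4}\tilde a^2).
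\end{equation}
With a gradient on $V_\mu$ or a commutator, the bound becomes $\mu^{2s}c^2a^2$, which is summable over $\mu\le1$. We shall also use $\frac{3\gamma}4-\frac32=\frac{3s}2$.

Large values of $\mu$ are treated through the identity, valid for every $\mu$,
\begin{equation}\label{Wmu}
W_\mu=V_\mu*\re\big(u_{>\mu/16}\,\overline{(u+u_{\le\mu/16})}\big).
\end{equation}

\begin{lemma}\label{short}
Let $\mu>\lambda^{-1}$ and let $g$ be a moderate factor. Let $T$ be a spatial multiplier supported in $|\xi|\le8$ whose kernel has $L^1$ norm $O(1)$. Then
\[
\|g\,T(W_\mu u)\|_1\lesssim\mu^{-\frac12}c^2\tilde a^2,\qquad\|T(W_\mu u)\|_2\lesssim\mu^{-\frac12}c^2\tilde a .
\]
\end{lemma}
\begin{proof}
Only the pieces $u_L$ with $L\sim\mu$ of the outer $u$ contribute. By \eqref{K2} and \eqref{B2},
\[
B_{1/\mu}(u_L,u)\lesssim\mu^{-\frac12-2s+}c\tilde a,\qquad B_{1/\mu}(g,u_{>\mu/16})\lesssim\mu^{-\frac d2-s+}c\tilde a .
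\]
Insert \eqref{Wmu} in \eqref{quad}. The total power of $\mu$ is $\frac{3-d}2-s+$, which is less than $-\frac12$. For the $L^2$ bound, replace $g$ by $T^*h$ with $\|h\|_2=1$. By \eqref{B2} and \eqref{B1}, the second estimate above then holds without the factor $\tilde a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Here $c\le1$. Let $v=u_{\le1}$ and $U_\mu=V_\mu*|v|^2$. The error in the equation of $v$ is $f=\sum_\mu f^\mu$, where $f^\mu=U_\mu v-P_{\le1}(W_\mu u)$. Since $\frac d{dt}E(v)=\re\int\bar v_tf$, it suffices to show
\begin{equation}\label{goal}
\sum_\mu\Big(\|\phi*\re(\overline{f^\mu}\nabla v-\bar v\nabla f^\mu)\|_1+\sup_{t_1}\Big|\re\int_0^{t_1}\!\!\int\bar v_tf^\mu\Big|\Big)\lesssim ca^2 .
\end{equation}
Both terms are bounded by sums of the expressions
\begin{equation}\label{expr}
\|\phi*(\bar g\,\partial f^\mu)\|_1,\qquad g\in\{v,\nabla v,v_t\},\quad\partial\in\{1,\nabla\}.
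\end{equation}
The operator $\partial$ acts on bounded frequencies, so it is an average.

\medskip\noindent{\bf Case 1: $\mu>\lambda^{-1}$.} Then $U_\mu=0$, and Lemma \ref{short} applies.

\medskip\noindent{\bf Case 2: $\kappa^2<\mu\le\lambda^{-1}$.} Split each of the four copies of $u$ in \eqref{expr} as
\[
u_{\le\lambda}+(u_{\le1/8}-u_{\le\lambda})+u_{>1/8}.
\]
The two parts of $f^\mu$ cancel unless one of its three inputs is $u_{>1/8}$. If all three remaining functions are $u_{\le\lambda}$, convolution with $\phi$ annihilates the product. So every surviving term has two high factors. The outer factors may be taken moderate, and \eqref{two} gives $O(c^2a^2)$.

\medskip\noindent{\bf Case 3: $\mu\le\kappa^2$.} Write $f^\mu=[W_\mu,P_{\le1}]u-(W_\mu-U_\mu)v$. The input and output of the commutator lie in $\frac12\le|\xi|\le4$. So in its contribution to \eqref{expr} we may replace $g$ by $P_{>1/8}g$. Both outer factors are then high, and we obtain $O(\mu^{2s}c^2a^2)$.

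The other term contributes $|v|^2\nabla(W_\mu-U_\mu)$ to the first expression in \eqref{goal}. Since
\[
W_\mu-U_\mu=V_\mu*\re\big(u_{>1}\,\overline{P_{>1/8}(u+v)}\big),
\]
both inner factors are high, and we again obtain $O(\mu^{2s}c^2a^2)$. Its contribution to the energy is
\[
-\frac12\sum_{L\ge2}\int_0^{t_1}\!\!\int\partial_tU_\mu\,\re\big(u_L\overline{(u+v)}\big).
\]
Split the symbol of $P_L$ into $O(1)$ real pieces $p_1(\xi/L)$, with $p_1$ supported in a ball of radius $\kappa/4$. Since $U_\mu$ has frequency at most $2\kappa^2$, we may replace $u+v$ by $p_2(D/L)u$, where $p_2$ is real and supported in the concentric ball of radius $\kappa$. By polarization it remains to prove, for $p\in\mathcal P$ and $w^\pm=p(D/L)u^\pm$, that
\begin{equation}\label{last}
\Big|\int_0^{t_1}\!\!\int\partial_tU_\mu\,|w^++w^-|^2\Big|\lesssim\mu^sL^{-2s+}ca^2 .
\end{equation}

For the cross term put $\Gamma(t)=\int\partial_tU_\mu\overline{w^+}w^-dx$ and $\Psi(t)=\int\Phi\,dx$. Estimate \eqref{K3} bounds $\|\Psi*\Gamma\|_{L^1}$. Since $\Psi$ has a finite first moment, \eqref{mass} gives
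\[
\Big|\int_0^{t_1}(\Gamma-\Psi*\Gamma)\Big|\lesssim\|\Gamma\|_{L^\infty}\lesssim\mu^{\frac\gamma2}L^{-2s+}c^3 .
\]

For the diagonal terms let $w=w^\pm$ and $\rho=\Phi_L*|w|^2$. By \eqref{K1}, \eqref{quad} and \eqref{L2}, uniformly over translations of $w$,
\begin{equation}\label{Uw}
\big\|(|\nabla U_\mu|+|\nabla\partial_tU_\mu|)|w|^2\big\|_1\lesssim\mu^{2s}L^{-2s+}c^2a^2,\qquad\|w\,\partial_tU_\mu\|_2\lesssim\mu^{\frac{3s}2}L^{-s+}ca .
\end{equation}
The transport equation gives
\[
\int_0^{t_1}\!\!\int\rho\,\partial_tU_\mu=\Big[\int\rho\,U_\mu\Big]_0^{t_1}-\int_0^{t_1}\!\!\int(j\cdot\nabla U_\mu+\sigma U_\mu).
\]
This obeys the bound in \eqref{last}, by \eqref{rho}, \eqref{mass} and \eqref{Uw}.

It remains to treat $|w|^2-\rho$. Since $\Phi$ has a finite first moment, this function is an average of $L^{-1}\nabla_{t,x}|w|^2$. By \eqref{beameq}, rescaled to frequency $L$, it is a sum of two terms. One is the spatial divergence of a field bounded by an average of $|w|^2$. We integrate it by parts and use the first bound in \eqref{Uw}. The other is an average of $L^{-1}\im(\bar w\,p(D/L)\omega^{-1}F)$. By \eqref{Uw} and \eqref{basic} it contributes
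\[
O\big(\mu^{\frac{3s}2}L^{-s+}ca\cdot L^{-2}L^{\frac32-s+}a\big).
\]
This proves \eqref{last}. Summing over $L\ge2$ and $\mu\le\kappa^2$ completes the proof of \eqref{goal}.
\end{proof}

\section{Transport estimate for the high frequency part}
The next estimate holds without any smallness assumption on $c_M$. Its main feature is that it is sublinear in $a_{\kappa M}$.

\begin{proposition}\label{high}
For $M\ge\kappa^{-2}$,
\[
\beta_M\lesssim(1+c_M)^Cc_M^\theta(c_M+a_{\kappa M})^{1-\theta}.
\]
\end{proposition}
\begin{proof}
Let $\delta\le\delta_0(1+c)^{-2}$ be dyadic, where $\delta_0\le\kappa^2$ is a small constant. We shall show that
\begin{equation}\label{delta}
\beta_M^2\lessapprox\delta^{-C}\tilde a^2+\delta^sa^2 .
\end{equation}
Since $\tilde a^2=(c/a)^{1/2}a^2$, the choice $\delta\sim\delta_0(1+c)^{-2}(c/a)^{1/(4C)}$ then proves the proposition. We decompose $F=\sum_\mu W_\mu u$. In both parts of Definition \ref{beta}, Lemma \ref{short} handles the terms with $\mu>\lambda^{-1}$. For $\mu\le\lambda^{-1}$ the outer $u$ may be taken moderate.

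\medskip\noindent{\bf Property (a).} For $\delta<\mu\le\lambda^{-1}$ use \eqref{Wmu} and \eqref{L2}, pairing the outer factor with $u_{>\mu/16}$. The latter is an average of $u_{>1}$ plus an average of $\mu^{-1}\nabla u_{\le1}$. By \eqref{K2}, these terms contribute $\lessapprox\delta^{-C}\tilde a$.

Let $\mu\le\delta$ and $R=1/\mu$. In $P_1(W_\mu u)$ the outer factor may be taken high. So \eqref{L2} and \eqref{pair} give a bound $\lessapprox\mu^{3s/2}a$. In $Q_{>1}P_{\le1}(W_\mu u)$, split each input by $Q_{\le\lambda}+Q_{>\lambda}$. At least one input carries $Q_{>\lambda}$. By \eqref{off}, it is the sum of a high factor and of
\begin{equation}\label{z}
z=Q_{>\lambda}u_{\le\lambda/8},\qquad\|z\|_2\lesssim a .
\end{equation}
Apply \eqref{L2} so that this input is $g_2$ or $g_3$. For the high part use \eqref{pair}. For $z$, \eqref{B1} and \eqref{mass} give $B_R(z,g)\lessapprox R^{\gamma/4}a\le R^{3/2}a$ for every factor $g$. The bound is again $\lessapprox\mu^{3s/2}a$, and the sum over $\mu\le\delta$ is $\lessapprox\delta^{3s/2}a$.

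\medskip\noindent{\bf Property (b).} We treat $w=w^+$, the other sign being the same. Put $T=p(D)\omega^{-1}$. By \eqref{beameq},
\[
\partial_t\rho-\nabla\cdot(\Phi*j_\omega)=-\sum_\mu\Phi*\im\big(\bar w\,T(W_\mu u)\big).
\]
Let $\delta<\mu\le\lambda^{-1}$. Since $T$ is supported in $|\xi|\ge\frac14$, one of the three inputs must be $u_{>\lambda}$. The factor $w$ is also high. By \eqref{two}, these terms have total $L^1$ norm $\lessapprox\delta^{-C}\tilde a^2$.

For $\mu\le\delta$ write
\[
T(W_\mu u)=[T,W_\mu]u+W_\mu\,\omega^{-1}w^-+W_\mu\,\omega^{-1}w^+ .
\]
In the commutator term both outer factors are high, so it contributes $O(\mu^{2s}c^2a^2)$ in $L^1$. The second term contributes $\lessapprox\mu^sa^2$, by \eqref{K3}. We sum the third term over $\mu\le\delta$ and use Lemma \ref{current}:
\[
-W_{\le\delta}\im(\bar w\,\omega^{-1}w)=\tfrac12\nabla\cdot(W_{\le\delta}\,j_{\omega^{-1}})-\tfrac12\nabla W_{\le\delta}\cdot j_{\omega^{-1}} .
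\]
The last product is $O(\delta^{2s}c^2a^2)$ in $L^1$, by the gradient form of \eqref{two}. We move the divergence into the current and set
\[
j=-\Phi*\big(j_\omega+\tfrac12W_{\le\delta}\,j_{\omega^{-1}}\big).
\]
By \eqref{mass}, $\|W_{\le\delta}\|_\infty\lesssim(1+c)^2\delta\le\delta_0$. So Lemma \ref{current} gives $|j-e\rho|\le\frac15\rho$ if $\delta_0$ is small. All remaining terms form $\sigma$, and \eqref{delta} follows.
\end{proof}

\section{Proof of Theorem \ref{main}}
We return to the original variables, and first take data in every $\cH^\ell$. Let $k$ be a large integer, to be chosen depending only on $d$ and $\gamma$. Proposition \ref{high} and Young's inequality give
\[
\beta_M\le\kappa^ka_{\kappa M}+C_k(1+c_M)^{C_0}c_M\qquad(M\ge\kappa^{-2}),
\]
with $C_0$ independent of $k$.

Put $S_N=\sum_{N'\ge N}\epsilon_{N'}^2$. Suppose that $N\ge\kappa^{-3}$ and $S_N\le1$, and let $\kappa^{-2}\le M\le N$. By \eqref{slow} we have $c_M\le(N/M)c_N$, and $c_{M'}\le N/M$ for all $M'\ge M$. Taking the weighted supremum over $M'\ge M$ in the last inequality, we get
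\[
a_M\le\kappa^ka_{\kappa M}+C_k(N/M)^{C_0+1}c_N .
\]
Let $k\ge C_0+2$. Iterate from $M=\kappa N$ until the index falls below $\kappa^{-2}$, and then use \eqref{terminal}. The resulting geometric series converges, so
\[
a_{\kappa N}\le C_k(c_N+N^{-k}\cX^3).
\]
Proposition \ref{low} now yields $\epsilon_N^2\le\iota_N^2+C_k(c_N^3+N^{-2k}\cX^6)$. The same holds at every frequency above $N$. Since $\sum_{N'\ge N}c_{N'}^2\lesssim S_N$, we have proved
\begin{equation}\label{boot}
S_N\le\sum_{N'\ge N}\iota_{N'}^2+C_kS_N^{3/2}+C_kN^{-2k}\cX^6\qquad\text{if }N\ge\kappa^{-3}\text{ and }S_N\le1 .
\end{equation}

Fix $\eta>0$ with $20\eta^2\le1$ and $C_k(20\eta^2)^{3/2}\le\eta^2$. Let $N_0$ be as in the theorem and put $A=\|(f_0,f_1)\|_{\cH^s}$. The potential energy of a function $g$ is $O(\|g\|_{\dot H^{\gamma/4}}^4)$, and $\frac\gamma4=\frac{1+s}2$. Hence
\[
\iota_N^2\lesssim d_N^2+d_N^4,\qquad d_N=N^{\frac{s-1}2}\|P_{\le N}(f_0,f_1)\|_{\cH^{(1+s)/2}}.
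\]
For $N_*\ge N_0$ we have $\sum_{N\ge N_*}d_N^2\lesssim\eta_0^2+(N_0/N_*)^{1-s}A^2$. So if $\eta_0$ is small, there is $N_*$ with
\[
\kappa^{-3}\le N_*\lesssim_k(N_0+A)^C,\qquad\sum_{N\ge N_*}\iota_N^2\le\eta^2 .
\]
Let $N_1\ge N_*$ be the least dyadic number with $C_kN_1^{-2k}\cX^6\le\eta^2$.

By \eqref{slow}, $S_N\le4\eta^2$ for large $N$. If $N\ge N_1$ and $S_{2N}\le4\eta^2$, then $S_N\le5S_{2N}\le20\eta^2$, and \eqref{boot} improves this to $S_N\le4\eta^2$. By downward induction $S_{N_1}\le1$. Using \eqref{slow} once more, we get $S_1\lesssim N_1^2$. Proposition \ref{crude} now gives
\[
\cX\lesssim N_1^{C_1}\lesssim_kN_*^{C_1}+\cX^{3C_1/k},
\]
where $C_1$ is independent of $k$. Choose $k\ge\max(C_0+2,6C_1)$. Since $\cX$ is finite, we conclude that $\cX\lesssim N_*^{C_1}$. This is \eqref{poly} for smooth data.

Now let $(f_0,f_1)\in\cH^s$, and choose $N_0$ as in the theorem. The data $P_{\le N}(f_0,f_1)$ satisfy the same hypotheses, so their solutions are uniformly bounded in $X^s(\R)$. By Proposition \ref{lwp}(iii) they converge as $N\to\infty$, and by \eqref{t1} the limit is a global solution. It obeys \eqref{poly}. Uniqueness, persistence of regularity and scattering follow from Proposition \ref{lwp}. A single $N_0$ serves for all data near a given point of $\cH^s$, so the same proposition gives the local Lipschitz dependence. \qed

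\section{Proof of Lemma \ref{key}}
We keep the conventions of Section 5. By Sobolev embedding and \eqref{basic},
\begin{equation}\label{ball}
\|\bu_{\le L}(t)\|_{L^2(B(x,R))}\lesssim R\,cL^{1-s+}\qquad(R\gtrsim1/L).
\end{equation}

\medskip\noindent{\bf Proof of \eqref{K2}.} For $\Lambda\ge8$ put $y=Q_{\le\Lambda L}\bu_{\le L}$ and $y'=Q_{\le\Lambda L'}\bu_{L'}$. The Bernstein inequality and Plancherel's theorem in time give
\[
\sup_t|y|^2\lesssim\Lambda^3L\,[u_{\le L}],\qquad[y']\lesssim\Lambda^2[u_{L'}].
\]
Since $u_{L'}$ is an average of $L'^{\,-1}\nabla u_{\le2L'}$, estimate \eqref{M} yields
\[
B_R(y,y')+L'^{\,-1}B_R(y,\nabla u_{\le L'})\lesssim\Lambda^{\frac52}R^2L^{\frac32-s+}L'^{\,-s+}c^2 .
\]
By \eqref{B1}, \eqref{off}, \eqref{basic} and \eqref{ball}, the remaining terms satisfy
\begin{equation}\label{rem}
\begin{aligned}
B_R(\bu_{\le L}-y,\bu_{L'})+L'^{\,-1}B_R(\bu_{\le L}-y,\nabla u_{\le L'})&\lesssim\Lambda^{-1}L^{-\frac12-s+}L'^{\,-s+}ca,\\
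B_R(y,\bu_{L'}-y')&\lesssim\Lambda^{-1}RL^{1-s+}L'^{\,-\frac12-s+}ca .
\end{aligned}
\end{equation}
As $RL'\gtrsim RL\gtrsim1$, the left side of \eqref{K2} is
\[
O\big(R^2L^{\frac32-s+}L'^{\,-s+}\,c\,(\Lambda^{\frac52}c+\Lambda^{-1}a)\big).
\]
We conclude by taking $\Lambda=8(a/c)^{1/4}$.

\medskip\noindent{\bf Proof of \eqref{K1}.} Fix $\chi\in C_c^\infty([\frac18,8])$ equal to $1$ on $[\frac14,4]$. For a beam $w=w^\pm$ of frequency $L'$ put $\tilde w=\chi(\pm D_t/L')w$ and $\rho=\Phi_{L'}*|w|^2$. On the Fourier support of $w-\tilde w$ we have $|\tau\mp\omega(\xi)|\gtrsim L'$. Also, $\tilde w$ is the convolution of $w$ with a Schwartz kernel on $\R^{1+d}$ at scale $1/L'$. By \eqref{half} and \eqref{basic} it follows that
\begin{equation}\label{shell}
\|w-\tilde w\|_2\lesssim aL'^{\,-\frac12-s+},\qquad|\tilde w|^2\lesssim\rho .
\end{equation}
Moreover, $\tilde w$ is an average of $L'^{\,-1}\nabla u_{\le4L'}$.

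It suffices to estimate $B_R(\bu_{\le L},w)$. Take $y$ as above with $\Lambda=8$, so that $[y]\lesssim[u_{\le L}]$. The terms $B_R(\bu_{\le L}-y,w)$ and $B_R(y,w-\tilde w)$ obey the two bounds in \eqref{rem}, and both of these are within \eqref{K1}. For the main term,
\[
B_R(y,\tilde w)^2\lesssim\sup_{x_0}\int[u_{\le L}](x)\,\Big(\sup_t\int_{B(x+x_0,R)}\rho(t)\Big)dx .
\]
Test \eqref{transport} against a cutoff adapted to $B(x,2R)$ and integrate in time. This gives
\[
\sup_t\int_{B(x,R)}\rho(t)\lesssim\int_{B(x,2R)}\int_\R\big(R^{-1}\rho+|\sigma|\big)dt .
\]
No initial value appears: if the right side is finite, the localized mass has infimum zero in time. Furthermore,
\[
\int_\R\rho\,dt=\phi_{L'}*[w]\lesssim\phi_{L'}*[\tilde w]+\phi_{L'}*[w-\tilde w].
\]
We use the second estimate of \eqref{M} for $[\tilde w]$, and the first for $[w-\tilde w]$ and for $\sigma$. With \eqref{shell} and \eqref{rho} we obtain
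\[
B_R(y,\tilde w)^2\lesssim R^3\cE_{2L}\big(L'^{\,-2}\cE_{8L'}+R^{-1}\|w-\tilde w\|_2^2+\|\sigma\|_1\big)\lesssim R^3L^{2-2s+}L'^{\,-2s+}c^2a^2 .
\]
This completes part (i), and its consequences in Section 5 are now available.

\medskip\noindent{\bf Transversal beams.} Let $w,w'$ be beams of frequencies $L,L'\ge\lambda/8$ whose velocities satisfy $|e-e'|\ge1$. We claim that
\begin{equation}\label{glimm}
B_R(w,w')\lesssim R^{\frac12}(LL')^{-s+}ca\qquad(R\ge1).
\end{equation}
Let $(\rho,j,\sigma)$ correspond to $w$, and let $(\rho',j',\sigma')$ correspond to any translate of $w'$. Put $e_0=(e-e')/|e-e'|$ and
\[
J(t)=\iint\arctan\Big(\frac{e_0\cdot(x-x')}R\Big)\rho(t,x)\rho'(t,x')\,dx\,dx'.
\]
By \eqref{transport},
\[
e_0\cdot\big(j(x)\rho'(x')-\rho(x)j'(x')\big)\ge\tfrac35\rho(x)\rho'(x').
\]
Differentiating $J$ and integrating over time, we find
\[
\frac1R\int_\R\iint_{|x-x'|\le R}\rho\rho'\lesssim\|\rho\|_{L^\infty L^1}\big(\|\rho'\|_{L^\infty L^1}+\|\sigma'\|_1\big)+\|\sigma\|_1\|\rho'\|_{L^\infty L^1}\lesssim(LL')^{-2s+}c^2a^2 .
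\]
By \eqref{shell} this bounds $B_R(\tilde w,\tilde w')$. The terms containing $w-\tilde w$ or $w'-\tilde w'$ are estimated by \eqref{B1} and \eqref{shell}. This proves \eqref{glimm}.

\medskip\noindent{\bf Proof of \eqref{K3}.} Let $R=1/\mu$. The function $U$ is a sum of terms $V_\mu*(g\bar g')$ with $g,g'\in\{u,u_{\le1},\partial_tu_{\le1}\}$, where $u$ occurs only if $L=1$. By \eqref{K1} or \eqref{pair}, and then by \eqref{L2},
\begin{equation}\label{gw}
B_R(g,w^\pm)+B_R(g',w^\pm)\lesssim R^{\frac32}L^{-s+}ca,\qquad\|Uw^\pm\|_2+\|U\tilde w^\pm\|_2\lessapprox\mu^{\frac{3s}2}L^{-s+}ca .
\end{equation}
In view of \eqref{shell}, we may therefore replace $w^\pm$ by $\tilde w^\pm$ in \eqref{K3}.

The product $\overline{\tilde w^+}\tilde w^-$ has time frequency at most $-\frac14$. Split $g$ and $g'$ by $Q_{\le\lambda}+Q_{>\lambda}$. Convolution with $\Phi$ annihilates the term in which both carry $Q_{\le\lambda}$. By symmetry we may thus assume that the inner functions are $Q_{>\lambda}g$ and an average of $g'$. As in \eqref{z},
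\[
Q_{>\lambda}g=z+\sum_{L'\ge\lambda/4}Q_{>\lambda}P_{L'}g,\qquad\|z\|_2\lesssim a .
\]
By \eqref{B1}, $B_R(z,\tilde w^\pm)\lesssim L^{-s+}ca$.

Each term of the series is a finite sum of averages of beams $w'$ of frequency $L'$. The velocities of $w^+$ and $w^-$ are opposite unit vectors. So the velocity of $w'$ is at distance at least $\sqrt2$ from one of them. In \eqref{quad}, pair $w'$ with that beam and use \eqref{glimm}. Pair $g'$ with the other beam and use \eqref{gw}. The sum over $L'$ converges, and the total, including the contribution of $z$, is
\[
O\big(\mu^\gamma R^{\frac12}R^{\frac32}L^{-2s+}c^2a^2\big)=O\big(\mu^{2s}L^{-2s+}c^2a^2\big).
\]
The argument used only Fourier supports and translation invariant norms of $w^\pm$, so it applies to their averages as well. This proves \eqref{K3} and completes the proof of Lemma \ref{key}. \qed

\end{document}
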